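\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\dd}{{\,\mathrm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\begin{document}

\title[Unconditional stability estimate]{Unconditional logarithmic
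stability of the inverse conductivity problem in the plane by partial
measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a \emph{log} type stability estimate for Calder\'on's problem
in the plane which requires no a priori regularity. The conductivities
are arbitrary measurable, uniformly elliptic symmetric matrices, and the
measurements are made on an arbitrary arc of the boundary. If two partial
Dirichlet-to-Neumann maps differ by $\eps$, then, after a quasiconformal
change of variables fixing the arc, the two Green operators differ by at
most $C|\log\eps|^{-\alpha}$. The exponent depends only on the
ellipticity constant. As a consequence we obtain an $L^2$ estimate of
optimal form for discontinuous isotropic conductivities with partial
data.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the stability of Calder\'on's problem
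\cite{C80} in two dimensions, when only a part of the boundary is
accessible and nothing is known about the conductivity except its
ellipticity bounds. For regular conductivities and full data, uniqueness
is due to Sylvester and Uhlmann \cite{SU87} in dimension $n\ge3$ and to
Nachman \cite{N96} in the plane. Alessandrini \cite{A88} proved
logarithmic stability, and Mandache \cite{M01} showed that the logarithm
cannot be avoided. Bounded measurable conductivities in the plane were
shown to be determined by Astala and P\"aiv\"arinta \cite{AP06}, and
anisotropic ones, up to a change of variables, by Astala, Lassas and
P\"aiv\"arinta \cite{ALP05}. The method of \cite{AP06} gives logarithmic
estimates under H\"older \cite{BFR07} or fractional Sobolev \cite{CFR10}
bounds, and weaker estimates under a general integral modulus of
continuity \cite{FP18}.

For partial data and $n\ge 3$, estimates of \emph{log-log} type were
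obtained in \cite{HW06}, \cite{CDR16}. Heck and Wang \cite{HW07}
expected a single logarithm to be the correct rate here as well. Using
Isakov's reflection \cite{I07}, they confirmed this when the
inaccessible part is flat or spherical. The same rate holds when the
conductivity is known near the boundary \cite{AK12}. Uniqueness from an
arbitrary boundary piece was proved in the plane in \cite{IUY10} for
regular coefficients, and in \cite{ALP05} for measurable ones when both
the partial Dirichlet-to-Neumann and the partial Neumann-to-Dirichlet map
are given. For smooth metrics and $n\ge3$ see the preprint \cite{OA26a}.

All the estimates just mentioned are conditional, since they need a bound
on the oscillation of the unknown coefficient. In $L^p$ norms this is
unavoidable, because a fine mixture can hardly be told from its
homogenized limit \cite{A07}, \cite{AC08}, \cite{FP18}. Without such a
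bound one can only hope to recover the conductivity in the sense of
$G$-convergence, and up to a change of variables. For full data in the
plane, continuity in this sense was proved by Faraco, Kurylev and Ruiz
\cite[Theorem 1.3]{FKR14}, after Alessandrini and Cabib \cite{AC07} had
treated divergence free matrices. These results combine uniqueness with
compactness and give no rate. We show that the rate is a single
logarithm, and that data on any arc suffice.

Let $\Omega\subset\R^2$ be a bounded simply connected domain with smooth
boundary. For $K\ge1$ let $\cM_K(\Omega)$ be the set of measurable real
symmetric matrix fields $\sigma$ with $K^{-1}I\le\sigma\le KI$. We
consider the problem
\begin{align}\label{bvp}
\begin{split}
\Div(\sigma\nabla u)&=0\quad\text{in}\;\Omega,\\
u&=f\quad\text{on}\;\partial\Omega.
\end{split}
\end{align}
Let $\Gamma$ be a closed arc of $\partial\Omega$ of positive length, or
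the whole boundary, and put $\Gamma_0=\partial\Omega\setminus\Gamma$.
Write $H^{1/2}_0(\Gamma)=\{f\in H^{1/2}(\partial\Omega):\supp
f\subset\Gamma\}$, with dual $H^{-1/2}(\Gamma)$. The partial
Dirichlet-to-Neumann map is
\[
\Lambda_{\sigma,\Gamma}:H^{1/2}_0(\Gamma)\to H^{-1/2}(\Gamma),\qquad
f\mapsto\sigma\nabla u\cdot\nu|_\Gamma,
\]
and $\|\cdot\|_*$ is the operator norm. If $F$ is a quasiconformal
homeomorphism of $\overline\Omega$ which is the identity on $\Gamma$, then
\[
F^*\sigma=(\det DF)\,DF^{-1}(\sigma\circ F)\,DF^{-T}
\]
has the same partial map as $\sigma$. Let $G_\sigma$ be the Green
operator, so that $u=G_\sigma g\in H^1_0(\Omega)$ solves
$-\Div(\sigma\nabla u)=g$. The distance
$\|G_\sigma-G_{\tilde\sigma}\|_{L^2\to L^2}$ metrizes $G$-convergence on
$\cM_K(\Omega)$. Our main result is the following.

\begin{thm}\label{main}
Let $\sigma_1,\sigma_2\in\cM_K(\Omega)$, $0<\eps\le\frac12$, and
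$\|\Lambda_{\sigma_1,\Gamma}-\Lambda_{\sigma_2,\Gamma}\|_*\le\eps$. Then
there is a $2K^2$-quasiconformal homeomorphism $F$ of $\overline\Omega$,
equal to the identity on $\Gamma$, such that
\begin{equation}\label{est}
\|G_{\sigma_1}-G_{F^*\sigma_2}\|_{L^2(\Omega)\to L^2(\Omega)}
\le C|\log\eps|^{-\alpha},
\end{equation}
where $\alpha>0$ depends only on $K$, and $C$ on $K,\Omega,\Gamma$. More
generally, if $1<q\le2$, $u=G_{\sigma_1}g$ and
$\tilde u=G_{F^*\sigma_2}\tilde g$, then
\begin{equation}\label{estloc}
\Big|\int_\Omega\eta\,(\sigma_1-F^*\sigma_2)\nabla u\cdot\nabla\tilde u
\dd x\Big|\le
C|\log\eps|^{-\alpha}\|\eta\|_{W^{1,\infty}}\|g\|_{L^q}\|\tilde g\|_{L^q},
\end{equation}
where $\alpha$ and $C$ now depend also on $q$.
\end{thm}

Estimate \eqref{est} is the case $\eta=1$, $q=2$ of \eqref{estloc}. For
isotropic conductivities with some fractional smoothness the change of
variables can be removed. Denote by $\hat\gamma$ the zero extension of
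$\gamma$.

\begin{cor}\label{cor}
Let $N,s>0$, and let $\gamma_1,\gamma_2$ be scalar functions with
$K^{-1}\le\gamma_j\le K$ and
\begin{equation}\label{apr}
\|\hat\gamma_j(\cdot-y)-\hat\gamma_j\|_{L^1(\R^2)}\le N|y|^s,
\qquad |y|\le1.
\end{equation}
If $\|\Lambda_{\gamma_1,\Gamma}-\Lambda_{\gamma_2,\Gamma}\|_*\le\eps$
with $0<\eps\le\frac12$, then
\begin{equation}\label{estiso}
\|\gamma_1-\gamma_2\|_{L^2(\Omega)}\le C|\log\eps|^{-\alpha},
\end{equation}
where $\alpha>0$ depends on $K,s$, and $C$ on $K,s,N,\Omega,\Gamma$.
\end{cor}

Condition \eqref{apr} holds on bounded subsets of $H^s$ and of $BV$, so
jumps across unknown curves are allowed.

\begin{rem}
The form of the modulus is optimal. By \cite{M01}, even for smooth
conductivities and full data, the right side of \eqref{estiso} cannot be
replaced by a function which decays faster than every power of
$1/|\log\eps|$. The same is true of \eqref{estloc}, because
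Section~\ref{iso} deduces \eqref{estiso} from it with the loss of a power
only. Our exponent $\alpha$ is not explicit. No analogue of
Theorem~\ref{main} is to be expected in $\R^3$, where according to
\cite{OA26b} uniqueness fails for bounded measurable scalar
conductivities.
\end{rem}

We describe the proof. In place of exponential solutions we use formal
powers in the sense of Bers \cite{B53}, of degree $m\sim|\log\eps|$,
whose only zero lies outside $\Omega$. The corresponding solutions for
$\sigma_2$ have no zeros in $\Omega$ either. Evaluating them at a point
defines a functional which vanishes on none of the formal powers for
$\sigma_1$. In Section~\ref{loc} we show that such a functional is nearly
a point evaluation, in analogy with the Gleason--Kahane--\.Zelazko theorem
\cite{KZ68}. The degree argument in the parameter that we use for this
goes back to \cite{AP06}. There, and in \cite{BFR07}, \cite{CFR10},
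\cite{FP18}, it is combined with high frequency asymptotics, which are not
uniform on $\cM_K$. We use no asymptotics. Among a bounded number of
consecutive dyadic frequencies there is one at which the medium is nearly
homogenized. At that frequency the uncertainty in the position of the
point can be halved, and the degree argument carries the gain to all lower
frequencies. Iteration yields a power of $m$. Sections~\ref{dip}
and~\ref{aniso} turn this into Theorem~\ref{main}.

\section{Preliminaries}

We identify $\R^2$ with $\C$ and write $\HH$ for the upper half-plane. If
$B$ is a disc, $tB$ is the concentric disc with $t$ times its radius.
Unless stated otherwise, $C$ and $\beta$ are large and small positive
constants depending only on $K$, which may change from line to line, and
$X\asymp Y$ means $C^{-1}Y\le X\le CY$. We fix an even mollifier $\Theta$
supported in $B(0,1)$ and put $\Theta_r=r^{-2}\Theta(\cdot/r)$.

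A function $f=u+iv\in W^{1,2}_{\rm loc}$ is called
\emph{$\sigma$-analytic} if $\nabla v=J\sigma\nabla u$, where $J$ is the
rotation by $\pi/2$. These functions form a \emph{real} vector space which
contains the complex constants, and they are $K$-quasiregular. We use the
following classical facts, see \cite{AIM09}.
\begin{itemize}
\item[(Q1)] A nonconstant quasiregular map is a holomorphic function of a
quasiconformal homeomorphism. So it is open, has positive local index, and
obeys the argument principle. It satisfies interior Caccioppoli and
H\"older estimates, and a nonnegative real affine function of its
components satisfies Harnack's inequality.
\item[(Q2)] If $\psi$ is $K$-quasiconformal on $2B$, then on $B$ it is
quasisymmetric with a distortion function of power type, and $\nabla\psi$
satisfies a reverse H\"older inequality with exponent $2+\beta$. The
numbers $\diam\psi(B)$ and $\|\nabla\psi\|_{L^2(B)}$ are comparable to the
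distance from the image of the center to $\psi(\partial B)$. They change
by a bounded factor if $B$ is replaced by an intersecting disc of
comparable size whose double lies in the domain.
\item[(Q3)] A family of $K$-quasiconformal maps which is bounded on one
disc is normal, and its limits are $K$-quasiconformal or constant. A
quasiconformal map of $\C$ into $\C$ is onto.
\end{itemize}
From homogenization theory \cite{JKO94} we need the following.
\begin{itemize}
\item[(G)] With $G$-convergence on every disc, $\cM_K(\C)$ is compact and
metrizable. Convergence in $L^1_{\rm loc}$ implies $G$-convergence. If
$\sigma_n$ $G$-converges to $\sigma$, then locally uniform limits of
$\sigma_n$-analytic functions are $\sigma$-analytic.
\end{itemize}

Our first lemma replaces the Riemann--Lebesgue lemma of \cite{AP06} and
\cite{HW07}. It says that, at a suitably chosen frequency, the phases of
all zero-free solutions are nearly proportional. The choice of the
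frequency uses a stationarity argument in the spirit of Furstenberg
\cite{F08}.

\begin{lma}\label{scale}
Let $\sigma_n\in\cM_K(\C)$ and $M_n\ge n$. Along a subsequence there are
numbers $N_n\in[M_n/\sqrt n,M_n]$ with the following property. Let
$f_n,\tilde f_n$ be zero-free $\sigma_n$-analytic functions on $B(0,n)$
whose logarithms are injective or constant. Suppose that, along a further
subsequence,
\[
\psi_n=\frac1{N_n}\log\frac{f_n}{f_n(0)}\to\psi,\qquad
\tilde\psi_n=\frac1{N_n}\log\frac{\tilde f_n}{\tilde f_n(0)}\to\tilde\psi
\]
locally uniformly, where the logarithms vanish at $0$. If $\psi$ is not
constant, then $\tilde\psi=\kappa\psi$ for some $\kappa\in\C$.
\end{lma}

\begin{proof}
Let $d(\sigma)$ be the distance, in a metric for (G), from $\sigma$ to the
constant matrices. For continuous functions $h$ on $\cM_K(\C)$ put
\[
Ph(\sigma)=\frac14\sum_{e\in\{0,1\}^2}h\big(\sigma((e+\cdot)/2)\big).
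\]
If $[y]_k$ is the lower left corner of the dyadic square of side $2^{-k}$
containing $y$, then
\[
P^kd(\sigma)=\int_{[0,1)^2}d\big(\sigma([y]_k+2^{-k}\cdot)\big)\dd y .
\]
By Lebesgue's differentiation theorem this tends to $0$ for every
$\sigma$. It follows that $l^{-1}\sum_{k<l}P^kd\to0$ \emph{uniformly} on
$\cM_K(\C)$. Indeed, otherwise a weak limit of measures
$l^{-1}\sum_{k<l}(P^*)^k\delta_{\sigma^l}$ would be a $P$-invariant
probability measure $\mu$ with $\int d\dd\mu>0$, whereas
$\int d\dd\mu=\int P^kd\dd\mu\to0$. Since $P$ is a contraction in the sup
norm, the same holds for averages over any $l$ consecutive values of $k$.
Hence we can choose $N_n=2^{k_n}\in[M_n/\sqrt n,M_n]$ such that
$\sum_{e\in\Z^2}2^{-|e|}P^{k_n}d(\sigma_n(e+\cdot))\to0$. Along a
subsequence,
\begin{equation}\label{good}
d\big(\sigma_n([y]_{k_n}+\cdot/N_n)\big)\to0\quad\text{for a.e. }y\in\C.
\end{equation}

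Let $\cJ_n$ and $\cJ$ be the densities of the complex two-forms
$\mathrm d\psi_n\wedge\mathrm d\tilde\psi_n$ and
$\mathrm d\psi\wedge\mathrm d\tilde\psi$. Then $\cJ_n\to\cJ$ as
distributions. Fix $R\ge1$, and let $e_n(y)$ be the mean of
$|\nabla\psi_n|^2+|\nabla\tilde\psi_n|^2$ over $B(y,R/N_n)$. By (Q2) the
functions $e_n$ are bounded in $L^{1+\beta}_{\rm loc}$, with a bound
independent of $R$ for large $n$. Put
\[
h_n=\big(|\cJ_n*\Theta_{R/N_n}|-C_0R^{-1}(1+e_n)\big)_+\le Ce_n .
\]
We claim that, for a suitable $C_0=C_0(K)$ and every $y$ as in
\eqref{good}, $h_n(y)\to0$ along any subsequence on which $e_n(y)$ is
bounded.

Set $\Psi_n(\xi)=N_n(\psi_n(y+\xi/N_n)-\psi_n(y))$, and define
$\tilde\Psi_n$ likewise. By (Q2), (Q3) we may assume that they converge on
$\C$ to maps $\Psi,\tilde\Psi$ which are quasiconformal or constant. We
may also assume that $f_n(y)/|f_n(y)|\to e^{i\theta}$, and that the fields
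in \eqref{good} converge to a constant matrix $\sigma_\infty$. Since
$N_n(y-[y]_{k_n})$ is bounded, (G) shows that $u+iv=e^{\Psi+i\theta}$ is
$\sigma_\infty$-analytic. Thus $u+iv/\sqrt{\det\sigma_\infty}$ is a
holomorphic function of the linear coordinate
$\zeta=\sigma_\infty^{-1/2}\xi$. Its logarithm is the composition of
$\Psi+i\theta$ with a homeomorphism of $\C$ at distance at most $C$ from
the identity. So this logarithm is entire and injective or constant, hence
affine. The same applies to $\tilde\Psi$, and therefore
\[
\Psi=a\zeta+E,\qquad\tilde\Psi=\tilde a\zeta+\tilde E,\qquad
|E|+|\tilde E|\le C .
\]
Integrating $\nabla\Psi$ against $\Theta_R$ gives
$|a|\le C(1+\liminf e_n(y)^{1/2})$. Now $\cJ_n*\Theta_{R/N_n}(y)$
converges to
\[
\int\Theta_R\dd\Psi\wedge\mathrm d\tilde\Psi
=\int\Theta_R\,\big(\mathrm dE\wedge\mathrm d\tilde\Psi
+a\dd\zeta\wedge\mathrm d\tilde E\big).
\]
After moving the derivatives from $E,\tilde E$ to $\Theta_R$, this is at
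most $CR^{-1}(1+\liminf e_n(y))$ in modulus. The claim follows.

By the claim and the uniform integrability of $e_n$, we have $h_n\to0$ in
$L^1_{\rm loc}$. Hence $\int_B|\cJ|\le C_B/R$ for each disc $B$, with
$C_B$ independent of $R$, and so $\cJ=0$. This means that
$\tilde\psi\circ\psi^{-1}$ is entire. It is injective or constant and
vanishes at $0$, so it is linear.
\end{proof}

As in \cite{I07} and \cite{HW07}, we shall reflect across the inaccessible
part. In the plane this needs no geometric assumption. By a conformal map
we may assume that $\Omega=D\cap\HH$ and
$\Gamma=\partial D\cap\overline\HH$, where $D=B(z_D,1)$, with $z_D=0$ if
$\Gamma_0\ne\emptyset$ and $z_D=2i$ otherwise. Conformal maps preserve
$\cM_K$ and the Dirichlet integral. The map from this model onto the
original domain is Lipschitz, so \eqref{estloc} for the model implies
\eqref{estloc} for the original domain. After multiplying $\eps$ by a
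constant depending on the original $\Omega,\Gamma$, the hypothesis of
Theorem~\ref{main} gives
\begin{equation}\label{data}
|\langle(\Lambda_{\sigma_1,\Gamma}-\Lambda_{\sigma_2,\Gamma})u,w\rangle|
\le\eps\|\nabla u\|_{L^2(\Omega)}\|\nabla w\|_{L^2(\Omega)}
\end{equation}
for all $u,w\in H^1(\Omega)$ which vanish on $\Gamma_0$. We extend each
$\sigma\in\cM_K(\Omega)$ by $I$ to $\HH$, and then to $\C$ by
$\sigma(\bar z)=S_0\sigma(z)S_0$, $S_0=\operatorname{diag}(1,-1)$.

We now construct the special solutions. Let $p=x_0+i$, where
$x_0=x_0(K)\ge100$ is fixed in Lemma~\ref{inj} below, and put
\[
\Delta=B(p,1/4),\qquad U=B(0,10)\cap\HH .
\]
For $m\ge1$ let $\cP_m=\cP_m(\sigma)$ be the real vector space of
$\sigma$-analytic functions on $\C\setminus\{p,\bar p\}$ which are bounded
at $\infty$, have poles of order at most $m$ at $p,\bar p$, and for which
$f(z)+\overline{f(\bar z)}$ is constant. In particular $\re f$ is constant
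on $\R$.

An element of $\cP_m$ is determined by its principal part $Q$ at $p$ and
its value at $\infty$, by Liouville's theorem. Both can be prescribed. To
see this, write $Q(z)-\overline{Q(\bar z)}=u^0+iv^0$, and let $w$ be the
finite energy solution of
$\Div(\sigma\nabla w)=\Div((I-\sigma)\nabla u^0)$ in $\C$ which is odd in
$\im z$. Take $u=u^0+w$, add to $v^0$ a potential of
$J(\sigma\nabla w+(\sigma-I)\nabla u^0)$, and adjust the constant. Thus
$\dim_\R\cP_m=2m+2$.

Every $f\in\cP_m$ maps $\R\cup\{\infty\}$ into a vertical segment. An arc
does not separate the plane, so this part of the boundary contributes
nothing when the argument principle is applied to values off the segment.
Together with openness this shows:
\begin{equation}\label{valence}
\text{a nonconstant $f\in\cP_m$ takes no value more than $m$ times in
$\HH$.}
\end{equation}
If $f$ has $m$ zeros in $\HH$, it consequently has no further zero in
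$\overline\HH\cup\{\infty\}$. In that case branches of $f^{1/m}$ and of
$\log f$ also map $\R\cup\{\infty\}$ into an arc, and the same way of
counting applies to them.

For $|b|<1$ let $\pi_b(f)\in\C^{m+1}$ consist of the Taylor coefficients
of order $0,\dots,m$ of $(z-p)^mf(z)$ at $p+b$. The map $\pi_b$ is
injective, by \eqref{valence} if $b\ne0$ and by Liouville's theorem if
$b=0$. So it is an isomorphism, and it depends smoothly on $b$. Define
\[
f_{b,c}=\pi_b^{-1}(0,\dots,0,c),\qquad V_b=\{f_{b,c}:c\in\C\}.
\]
Then $f_{0,c}=c$, and for $b\ne0$ the space $V_b$ consists of the elements
with a zero of order $m$ at $p+b$. Differentiating the definition, we find
that the derivative $\dot f$ of $f_{b,c}$ in the direction $\dot b\in\C$
satisfies
\begin{equation}\label{deriv}
\dot f\equiv\pi_b^{-1}(0,\dots,0,-m\dot bc,0)\pmod{V_b}.
\end{equation}
The point is that the right side depends only on the complex product
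$\dot bc$. At $b=0$ it says that $\dot f\in\cP_1$ has residue $-m\dot bc$
at $p$. We denote by $\phi_c\in\cP_1$ the \emph{dipole solution} with
residue $c$ at $p$ and $\phi_c(\infty)=0$.

\begin{lma}\label{powers}
There is an absolute constant $b_0\in(0,1/16)$ such that the following
holds for $0<|b|\le b_0$ and $f\in V_b\setminus\{0\}$. The function
$\psi=\log f$ is single-valued and injective on
$\HH\setminus\overline B(p,1/8)$, and
\begin{align}
&|\psi(z)-\psi(z')|\asymp m|b||z-z'|,\qquad z,z'\in\partial\Delta,
\label{bilip}\\
&\diam\psi(\HH\setminus\Delta)+\|\nabla\psi\|_{L^2(\HH\setminus\Delta)}
\le Cm|b|,\label{upper}\\
&\diam\psi(B)\ge C^{-1}r^Cm|b|\quad\text{if $B$ has radius $r\le1$ and
$2B\subset U$.}\label{lower}
\end{align}
For $c\ne0$ the function $\phi_c$ is injective in $\HH$ and satisfies the
same estimates with $|c|$ in place of $m|b|$.
\end{lma}

\begin{proof}
The root $f^{1/m}$ is single-valued in $\HH$ and has one simple pole, so
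it is injective. By the area theorem in $B(p,1)$, it is a multiple of
$h-h(p+b)$, where $h=(z-p)^{-1}+\sum_{k\ge1}a_k(z-p)^k$ and
$\sum k|a_k|^2\le1$. Hence $\psi=m\log(1-h/h(p+b))+{\rm const}$, which
gives \eqref{bilip} for small $b_0$. By the argument principle,
$\psi(\HH\setminus\Delta)$ is enclosed by the curve $\psi(\partial\Delta)$.
This bounds its diameter and its area, and proves \eqref{upper}. Estimate
\eqref{lower} follows from \eqref{bilip} and (Q2) along a chain of at most
$C(1+|\log r|)$ discs. The proof for $\phi_c$ is the same.
\end{proof}

\begin{lma}\label{inj}
If $x_0$ is large enough, depending on $K$, then there is $c_*$ with
$|c_*|=1$ such that $\phi_*=\phi_{c_*}$ is injective on $B(0,40)$.
\end{lma}

\begin{proof}
Since $\phi_c$ is imaginary on $\R$, the coefficient of $1/z$ at $\infty$
is imaginary. It is real linear in $c$, so it vanishes for some unit
$c_*$. By (Q1), $\phi_*$ is a rational function of a $K$-quasiconformal
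map $h$ of $\C$. We may assume that $h$ commutes with conjugation and that
$h(p)=p$. The rational function has simple poles at $p,\bar p$ and a
double zero at $\infty$, so it is a multiple of $((\zeta-x_0)^2+1)^{-1}$.
This is injective on each side of the line $\re\zeta=x_0$. As
$x_0\to\infty$, quasisymmetry gives $|h(0)-p|\to\infty$ and
$\diam h(B(0,40))=o(|h(0)-p|)$, uniformly in $\sigma$. Since $h(0)$ is
real, $h(B(0,40))$ then lies on one side of the line.
\end{proof}

\section{Localization of zero-free functionals}\label{loc}

In this section there is only one conductivity. We call a real linear map
$\ell:\cP_m\to\C$ \emph{admissible} if $\ell(c)=c$ for all constants $c$,
and $\ell(f)\ne0$ for all $f\in V_b\setminus\{0\}$, $|b|\le b_0$.
Evaluation at a point of $U$ is admissible. Our aim is an approximate
converse.

For $f=f_{b,c}\ne0$ and $z\in U$, we let $\log(\ell(f)/f(z))$ be the
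branch which is continuous in $(b,c,z)$ and vanishes for $b=0$. If $b\ne0$
and this logarithm vanishes, we call $z$ the \emph{position} of $f$. There
is at most one position, because $\log f$ is injective.

For $z\in U$ and $c\ne0$ define the function $g_z^c$ on $|b|\le b_0$ by
\begin{equation}\label{defg}
\re\big(c\,\ell(f)\big)=\re\big(c\,e^{g_z^c(b)}f(z)\big)\quad
\text{for all }f\in V_b,\qquad g_z^c(0)=0 .
\end{equation}
This makes sense because $\ell$ and evaluation at $z$ are both
isomorphisms of $V_b$ onto $\C$. The function is smooth in $b$ and
continuous in $(b,c,z)$.

\begin{lma}\label{gprop}
Let $\ell$ be admissible.
\begin{itemize}
\item[(a)] $g_z^c$ is a locally quasiregular function of $b$.
\item[(b)] For fixed $b,z$, the sets $\{g_z^c(b):c\ne0\}$ and
$\{\log(\ell(f)/f(z)):f\in V_b\setminus\{0\}\}$ coincide. The imaginary
parts of their elements differ by less than $\pi$.
\item[(c)] $g_z^c(b)-g_{z'}^c(b)=\log f(z')-\log f(z)$ for some
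$f\in V_b\setminus\{0\}$.
\item[(d)] For fixed $c$ and a dense set of $z\in U$, the zero of $g_z^c$
at $b=0$ has index one.
\end{itemize}
\end{lma}

\begin{proof}
(a) Put $W=ce^{g_z^c}$ and $S_bc'=f_{b,c'}(z)$. Since $S_0$ is the
identity, $\det S_b>0$. At a given $b$, the functional
$\lambda(f)=\re(c\ell(f)-W(b)f(z))$ vanishes on $V_b$. By \eqref{deriv},
$\lambda(\dot f)=\re(\tau\dot bc')$ for some $\tau\in\C$, where $\dot f$
is the derivative of $f_{b,c'}$. On the other hand, differentiation of
\eqref{defg} gives $\lambda(\dot f)=\re(DW(\dot b)\,S_bc')$. Hence
$S_b^tDW(\dot b)=\tau\dot b$, the transpose being taken for the pairing
$\re(vw)$. So $DW$ is zero, or preserves orientation and has the same
distortion as $S_b$.

(b) The map $f(z)\mapsto\ell(f)$, $f\in V_b$, has positive determinant. So
it has the form $v\mapsto\mu v+\nu\bar v$ with $|\nu|<|\mu|$, and then
$e^{g_z^c}=\mu+\bar\nu\bar c/c$. Both sets are therefore the image of the
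circle with center $\mu$ and radius $|\nu|$ under the same branch of the
logarithm.

(c) Let $\tilde g_z$ be defined by \eqref{defg} with $\ell$ replaced by
evaluation at $z'$. Then $g_z^c(b)=g_{z'}^c(b)+\tilde g_z^{c'}(b)$ with
$c'=c\exp g_{z'}^c(b)$. Now apply (b) to $\tilde g_z$.

(d) At $b=0$ the proof of (a) shows that $DW$ is complex linear, and that
it vanishes only if $\re(c\ell(\phi))=\re(c\phi(z))$ for all
$\phi\in\cP_1$. Since $\phi_1$ is an open map, this cannot hold on an open
set of $z$.
\end{proof}

We have no useful bound for the distortion in (a), and only its
topological consequences will be used. For a closed disc $B\subset U$
define the \emph{local frequency}
\[
\omega_B(b)=\max_{f\in V_b\setminus\{0\}}\diam\,(\log f)(B).
\]
It is continuous and vanishes only at $b=0$. We say that $\ell$ is
\emph{$(B,M)$-localized} if $\omega_B>M$ on $|b|=b_0$, and if every
$f\in V_b\setminus\{0\}$ with $0<\omega_B(b)\le M$ has a position, which
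lies in $B$. We refer to $\omega_B(b)$ as the \emph{level} of $f$.

\begin{lma}\label{maxpr}
Let $3B\subset U$, let $\ell$ be $(B,M)$-localized, and let $0<M'\le M$
and $\cD=\{b:\omega_B(b)<M'\}$.
\begin{itemize}
\item[(i)] For $z\in U\setminus B$, the only zero of $g_z^c$ in
$\overline\cD$ is $b=0$, and $\deg(g_z^c,\cD,0)=1$.
\item[(ii)] If the positions at level $M'$ lie in a closed disc
$B'\subset2B$, then so do the positions at all lower levels.
\item[(iii)] $\ell(\phi)\in\phi(B)$ for every $\phi\in\cP_1$.
\end{itemize}
\end{lma}

\begin{proof}
For $b\ne0$, Lemma~\ref{gprop}(b) says that $z$ is the position of some
$f\in V_b$ exactly when $g_z^c(b)=0$ for some $c$. This gives the first
part of (i). The degree is locally constant in $z$, so it is one by
Lemma~\ref{gprop}(d).

Under the hypothesis of (ii), $\deg(g_z^c,\cD,0)$ is defined for $z$ in
the connected set $3B\setminus B'$, and by (i) it equals one there. All
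zeros have positive index and $b=0$ is one of them, so there is no other.

For (iii), note that $f_{tb,1}=1+t\phi+o(t)$ as $t\to0$, where
$\phi\in\cP_1$ has residue $-mb$. We have $\ell(f_{tb,1})=f_{tb,1}(z_t)$
with $z_t\in B$. Subtract $1$, divide by $t$ and let $t\to0$.
\end{proof}

The next proposition is the main step of the paper.

\begin{prop}\label{halve}
There is $A=A(K)\ge4$ with the following property. Let $B$ be a closed
disc of radius $r$ with $AB\subset U$, let $M\ge A$, and let $\ell$ be
$(B,M)$-localized. Then $\ell$ is $(B',M/A)$-localized for a closed disc
$B'$ of radius $r/2$ with center in $B$.
\end{prop}

\begin{proof}
It suffices to find $n=n(K)\ge4$ such that, if $nB\subset U$ and $M\ge n$,
then the positions at some level $M'\in[M/n,M]$ form a set of diameter at
most $r/2$. Indeed, let $B'$ be centered at one of them. By
Lemma~\ref{maxpr}(ii) it contains all positions at lower levels. Since
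$\omega_B\le C\omega_{B'}$ by (Q2), $\ell$ is $(B',M'/C)$-localized.

Suppose that there is a counterexample for every $n$. The conductivity,
the degree $m$ and the functional all depend on $n$. We translate and
dilate the $z$-plane so that $B=\overline B(0,1)$, choose $N_n$ by
Lemma~\ref{scale}, and put $\cD_n=\{\omega_B<N_n\}$. We pass to
subsequences freely. The symbol $o(1)$ refers to $n\to\infty$, uniformly
in $b\in\overline{\cD_n}$ and locally uniformly in $z$.

\emph{Step 1: the phases.} For $b\in\overline{\cD_n}$ and
$f\in V_b\setminus\{0\}$ let $\psi_f=N_n^{-1}\log(f/f(0))$. These maps
form a normal family, since $\diam\psi_f(B)\le1$. Choosing for each $n$
one of them with $\diam\psi_f(B)=1$, we obtain in the limit a
$K$-quasiconformal map $\chi$ of $\C$ with $\chi(0)=0$ and
$\diam\chi(B)=1$. By Lemma~\ref{scale}, every limit of maps $\psi_f$ is a
complex multiple of $\chi$. For two elements of the same $V_b$ the
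functions $\im\psi_f$ differ by at most $\pi/N_n$, by
Lemma~\ref{gprop}(b) applied to point evaluations. So in the limit they
give the same multiple. Putting $\kappa_n(b)=\psi_{f_{b,1}}(1)/\chi(1)$,
we conclude that, uniformly in $f\in V_b\setminus\{0\}$,
\begin{equation}\label{phase}
\psi_f=\kappa_n(b)\chi+o(1),\qquad|\kappa_n(b)|=\omega_B(b)/N_n+o(1).
\end{equation}
Fix any sequence $c_n\ne0$, and for $w=\chi(z)\in\C$ write
$H_{n,w}=g_z^{c_n}/N_n$. From Lemma~\ref{gprop}(b),(c), the localization
in $B$, and $|\chi|\le1$ on $B$, we get
\begin{equation}\label{Hn}
H_{n,w}=H_{n,0}-w\kappa_n+o(1),\qquad|H_{n,0}|\le|\kappa_n|+o(1).
\end{equation}

\emph{Step 2: a holomorphic limit.} Let $|w-3|\le1$. Then $z\notin B$, and
\[
|\kappa_n|-o(1)\le|H_{n,w}|\le5|\kappa_n|+o(1).
\]
In particular $|H_{n,w}|>1/2$ on $\partial\cD_n$. By Lemma~\ref{maxpr}(i),
$H_{n,w}$ takes each value of modulus at most $1/2$ exactly once in
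$\cD_n$. We may therefore use $t=H_{n,3}(b)$, $|t|\le1/12$, as an
orientation preserving coordinate, and regard $\kappa_n$ and $H_{n,w}$ as
functions of $t$. For all $w\in\C$,
\begin{equation}\label{Ht}
H_{n,w}(t)=t-(w-3)\kappa_n(t)+o(1).
\end{equation}
If $|w-3|\le1$, then $|H_{n,w}(t)|\le5/12+o(1)$, so $H_{n,w}$ is injective
in $t$. Thus for $t\ne t'$ the continuous function
$w\mapsto H_{n,w}(t)-H_{n,w}(t')$ has no zero in this disc, and its
winding number on $|w-3|=1$ vanishes. By \eqref{Ht} this forces
\[
|\kappa_n(t)-\kappa_n(t')|\le|t-t'|+o(1).
\]
Hence a subsequence of $\kappa_n$ converges uniformly to a Lipschitz
function $\kappa(t)$.

For every $w\in\C$, the map $t-(w-3)\kappa(t)$ is a uniform limit of
locally quasiregular maps. So its local degrees are nonnegative, and so is
its Jacobian wherever $\kappa$ is differentiable. At such points
\[
|1-v\,\partial\kappa|\ge|v|\,|\bar\partial\kappa|\qquad\text{for all }
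v\in\C .
\]
Take $v=1/\partial\kappa$, or let $v\to\infty$ if $\partial\kappa=0$. We
find $\bar\partial\kappa=0$ a.e., so $\kappa$ is holomorphic.

By \eqref{Hn}, $2|\kappa(t)|\le|t|\le4|\kappa(t)|$. We apply Schwarz's
lemma to the bounded holomorphic function $t/\kappa(t)$ and use
$H_{n,0}=t+3\kappa_n+o(1)$. This gives $\zeta\in\C$ such that
\begin{equation}\label{taylor}
|H_{n,0}(b)-\zeta\kappa_n(b)|\le C|\kappa_n(b)|^2+o(1)\quad
\text{if }b\in\cD_n,\ |\kappa_n(b)|\le1/60,
\end{equation}
with an absolute constant $C$. Suppose that another sequence $c_n'$ leads
to $\zeta'$. By Lemma~\ref{gprop}(b), the change from $c_n$ to $c_n'$
alters $\im H_{n,0}$ by $o(1)$. Hence
$|\im((\zeta-\zeta')\kappa)|\le C|\kappa|^2$ for all $\kappa$ in a
neighborhood of $0$, and $\zeta=\zeta'$.

\emph{Step 3: conclusion.} Let $\theta\in(0,1/100)$ be a constant. For
large $n$ we have $\theta N_n\in[M_n/n,M_n]$. So by assumption there are
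two positions $z_n,z_n'\in B$ at level $\theta N_n$ with
$|z_n-z_n'|>1/2$. By Lemma~\ref{gprop}(b) there are $c_n$, and $b_n$ at
this level, with $g_{z_n}^{c_n}(b_n)=0$. From \eqref{phase}, \eqref{Hn}
and \eqref{taylor} we obtain $|\chi(z_n)-\zeta|\le C\theta+o(1)$. The same
holds for $z_n'$, with the same $\zeta$. But
$|\chi(z_n)-\chi(z_n')|\ge C^{-1}$ by (Q2). For $\theta$ small this is a
contradiction.
\end{proof}

\section{Stability estimate for the dipole solutions}\label{dip}

Let $\sigma_1,\sigma_2$ satisfy \eqref{data}. We may assume that $\eps$ is
small, since otherwise Theorem~\ref{main} holds with $F={\rm id}$. The
notation $V_b$, $\phi_c$, $\phi_*$ refers to $\sigma_1$. Let
$T:\cP_m(\sigma_1)\to\cP_m(\sigma_2)$ be the real linear map which
preserves the principal part and the value at $\infty$. Then $T\phi_c$ are
the dipole solutions for $\sigma_2$.

\begin{prop}\label{dipole}
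There is a $2K^2$-quasiconformal homeomorphism $F$ of $\overline\Omega$,
equal to the identity on $\Gamma$, such that
\[
\|(T\phi_c)\circ F-\phi_c\|_{L^\infty(\Omega)}\le C|\log\eps|^{-\beta}|c|,
\qquad c\in\C .
\]
\end{prop}

\begin{proof}
\emph{Step 1: comparison outside $\Omega$.} Let $f\in\cP_m(\sigma_1)$, and
let $u_1,u_2$ be the real parts of $f-f(\infty)$ and $Tf-f(\infty)$. They
vanish on $\R$. Let $u_1'$ equal $u_1$ outside $\Omega$ and solve
\eqref{bvp} for $\sigma_2$ with boundary value $u_1$. The function
$w=u_2-u_1'$ has finite energy in $\HH$. Subtracting the two equations and
testing with $w$ gives
\[
\int_\HH\sigma_2\nabla w\cdot\nabla w\dd x
=\langle(\Lambda_{\sigma_1,\Gamma}-\Lambda_{\sigma_2,\Gamma})u_1,w\rangle .
\]
So $\|\nabla w\|_{L^2(\HH)}\le C\eps\|\nabla f\|_{L^2(\Omega)}$ by
\eqref{data}. Let $X$ be the union of $\overline\Omega$ and its mirror
image. The function $Tf-f$ is holomorphic off $X$, vanishes at $\infty$,
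and has real part $w$ in $\HH\setminus\Omega$. Therefore
\begin{equation}\label{ext}
|Tf-f|+|(Tf-f)'|\le C\eps\big(1+\dist(\cdot,X)^{-1}\big)
\|\nabla f\|_{L^2(\Omega)}\quad\text{in }\C\setminus X .
\end{equation}

\emph{Step 2: the change of variables.} By Lemmas~\ref{powers}
and~\ref{inj}, (Q2) and Koebe's theorem, $\phi_*$ is $C$-bi-Lipschitz on
the circle $|z|=30$. By \eqref{ext} the same is true of $T\phi_*$. Hence
$T\phi_*$ is injective on $B(0,30)$, and
$T\phi_*(B(0,25))\supset\phi_*(B(0,20))$. So
\[
F_0=(T\phi_*)^{-1}\circ\phi_*
\]
is $K^2$-quasiconformal on $B(0,20)$ and commutes with conjugation. Both
factors and their inverses satisfy uniform H\"older estimates. Combining
them with \eqref{ext} we get
\begin{equation}\label{nearid}
|F_0(z)-z|\le\tau:=C\eps^\beta,\qquad z\in B(0,15)\setminus X .
\end{equation}
In particular $F_0(U)\subset\HH$, and $F_0$ is holomorphic for
$1+\tau<|z-z_D|<3/2$. By Cauchy's estimate, $|F_0'-1|\le C\sqrt\tau$ on
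the ring $1+\sqrt\tau\le|z-z_D|\le\lambda:=1+2\sqrt\tau$. Let $\vartheta$
be a radial cutoff about $z_D$ which passes from $1$ to $0$ across this
ring, with $|\nabla\vartheta|\le C/\sqrt\tau$, and put
$F_1=z+\vartheta(F_0-z)$. Then $|DF_1-I|\le C\sqrt\tau$ on the ring. So
$F_1$ is $2K^2$-quasiregular on $\lambda D$ and is the identity on its
boundary, hence a homeomorphism of $\lambda D$. The map
\[
F(z)=z_D+\lambda^{-1}\big(F_1(z_D+\lambda(z-z_D))-z_D\big)
\]
is a homeomorphism of $\overline D$ which fixes $\partial D$ pointwise. If
$z_D=0$ it commutes with conjugation, so in both cases $F(\Omega)=\Omega$.
Moreover $|F-F_0|\le C\eps^\beta$ on $\Omega$. Since $T\phi_c$ is H\"older
continuous on $B(0,30)$, it is enough to prove the estimate with $F_0$ in
place of $F$.

\emph{Step 3: admissible functionals.} Let $m=[\beta_1|\log\eps|]$ with a
small constant $\beta_1$, and let $f\in V_b\setminus\{0\}$,
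$0<|b|\le b_0$. By \eqref{upper}, $|f|$ varies at most by a factor
$e^{Cm}$ on $\HH\setminus\Delta$, and
$\|\nabla f\|_{L^2(\Omega)}\le Cm|b|\sup_\Omega|f|$. So \eqref{ext} gives
\begin{equation}\label{ratio}
|\log(Tf/f)|\le\eps^{1/2}m|b|\quad\text{on }
\{z\in\HH\setminus\Delta:\dist(z,\Omega)\ge1/4\},
\end{equation}
and the same bound for the derivative on $\partial\Delta$. By Rouch\'e's
theorem $Tf$ has $m$ zeros in $\Delta$. By \eqref{valence} it has no
others in $\overline\HH$, and $\log Tf$ is single-valued on
$\HH\setminus\Delta$. By \eqref{bilip} this logarithm is injective on
$\partial\Delta$. By the argument principle it is then injective on
$\HH\setminus\overline\Delta$.

It follows that for $z\in U$ the functional
\[
\ell_z(f)=Tf(F_0(z))
\]
is admissible. Put $\psi=\log f$ and $\tilde\psi=(\log Tf)\circ F_0$, with
the branches matched by \eqref{ratio}. Both maps are $K^3$-quasiconformal
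on $U$, and $\zeta$ is the position of $f$ for $\ell_z$ if and only if
$\psi(\zeta)=\tilde\psi(z)$.

For $z=x+iy$ with $|x|\le1$ and $0<y\le4$, let $B_z=\overline B(z,y/(4A))$.
Suppose that $\ell_z$ is $(B_z,M)$-localized and $A^j\le M$. Applying
Proposition~\ref{halve} $j$ times, we obtain a disc $B^j\subset2B_z$ such
that
\begin{equation}\label{iter}
\ell_z\text{ is $(B^j,A^{-j}M)$-localized},\qquad\diam B^j\le2^{-j}y,
\qquad z\in B^j .
\end{equation}
The last assertion follows from Lemma~\ref{maxpr}(iii), because
$\ell_z(\phi_*)=\phi_*(z)$ and $\phi_*$ is injective.

\emph{Step 4: descent to the inaccessible boundary.} We claim that there
is $\nu=\nu(K)$ such that
\begin{equation}\label{descent}
\ell_z\text{ is $(B_z,C^{-1}my^\nu)$-localized whenever $my^\nu\ge C$.}
\end{equation}
If $7/2\le y\le4$, then \eqref{ratio}, \eqref{nearid} and \eqref{upper}
give $|\tilde\psi(z)-\psi(z)|\le C\eps^\beta m|b|$. By \eqref{lower} and
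(Q2), $\psi(B_z)$ contains the disc of radius $C^{-1}m|b|$ about
$\psi(z)$. So all positions lie in $B_z$, and $\ell_z$ is
$(B_z,C^{-1}m)$-localized.

Next let $z_n=x+iy_n$ and $y_n=y_0(1-s)^n$, where $15/4\le y_0\le4$ and
$s=s(K)\le1/20$ will be chosen. Every point under consideration occurs in
such a sequence, and $z_0,z_1$ have just been treated. Assume that
$\ell_{z_k}$ is $(B_{z_k},M)$-localized for $k=n,n+1$. Choose $j$ with
$2^{-j}\le s$. Let $C_1\ge A^j$ be large, suppose $M\ge C_1$, and let
$f\in V_b\setminus\{0\}$ with $0<\omega_{B_{z_{n+2}}}(b)\le M/C_1$. The
local frequencies of $2B_{z_n}$, $2B_{z_{n+1}}$ and $B_{z_{n+2}}$ are
comparable. So by \eqref{iter} there are points $\zeta_n,\zeta_{n+1}$ with
\[
\psi(\zeta_k)=\tilde\psi(z_k),\qquad|\zeta_k-z_k|\le sy_n,\qquad k=n,n+1 .
\]
The quasisymmetry of $\tilde\psi$ gives
\[
|\tilde\psi(z_{n+2})-\psi(\zeta_{n+1})|\le C|\psi(\zeta_n)-\psi(\zeta_{n+1})|.
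\]
Since $|\zeta_n-\zeta_{n+1}|\le3sy_n$, the quasisymmetry of $\psi$ shows
that $\tilde\psi(z_{n+2})\in\psi(B(\zeta_{n+1},Csy_n))$, with $C$
independent of $s$. For small $s$ this disc lies in $B_{z_{n+2}}$. Also
$\omega_{B_{z_{n+2}}}>M/C_1$ on $|b|=b_0$, by comparability. Hence
$\ell_{z_{n+2}}$ is $(B_{z_{n+2}},M/C_1)$-localized. By induction,
\eqref{descent} holds with $\nu$ defined by $(1-s)^\nu=1/C_1$.

Finally let $z\in\Omega$. If $y\ge m^{-1/(2\nu)}$, we use \eqref{iter}
with $M=C^{-1}\sqrt m$ and the largest possible $j$, so that
$\diam B^j\le Cm^{-\beta}$. By Lemma~\ref{maxpr}(iii) and the H\"older
continuity of $\phi_c$,
\[
|T\phi_c(F_0(z))-\phi_c(z)|\le\diam\phi_c(B^j)\le Cm^{-\beta}|c| .
\]
Both $\phi_c$ and $(T\phi_c)\circ F_0$ are H\"older continuous on
$B(0,10)$ with norm at most $C|c|$. So the estimate extends, with a
smaller $\beta$, to $y<m^{-1/(2\nu)}$.
\end{proof}

\section{Stability estimate for the anisotropic conductivity}\label{aniso}

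We now pass from the dipole solutions to all solutions. This is a
quantitative form of Tartar's method of oscillating test functions. It
rests on the fact that, on small discs, every solution is close to a
dipole solution. For related regularity results in harmonic coordinates
see \cite{OZ07}.

\begin{lma}\label{excess}
Let $\sigma\in\cM_K(\Omega)$, and let $(\phi_c)_{c\in\C}$ be any real
linear family of $\sigma$-analytic functions on $\Omega$, injective for
$c\ne0$. Write $B_r=B(z_0,r)$, assume $B_{8R}\subset\Omega$, and put
$\|c\|=\|\nabla\phi_c\|_{L^2(B_R)}$. If $h$ is $\sigma$-analytic on
$B_{2R}$ and $\|\nabla h\|_{L^2(B_{2R})}\le1$, then there is $a_0\in\C$
with $\|a_0\|\le C$ and
\[
\|\nabla(h-\phi_{a_0})\|_{L^2(B_\rho)}\le C(\rho/R)^\beta
\max_{\|c\|=1}\|\nabla\phi_c\|_{L^2(B_\rho)},\qquad0<\rho\le R/4 .
\]
\end{lma}

\begin{proof}
We may assume that $h$ and all $\phi_c$ vanish at $z_0$. For $z\ne z_0$
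the map $S(z):c\mapsto\phi_c(z)$ is invertible. Put $a(z)=S(z)^{-1}h(z)$,
and let $r\le R$. If $c$ lies outside the convex hull of
$a(\partial B_r)$, then $h-\phi_c=S(z)(a(z)-c)$ has the same winding
number on $\partial B_r$ as a nonzero $\phi_{c'}$, namely one. So it
vanishes in $B_r$ only at $z_0$. Thus $a(B_r\setminus\{z_0\})$ lies in the
convex hull of $a(\partial B_r)$.

Differentiating $h=Sa$ gives $S(z)Da(z)=D(h-\phi_c)(z)|_{c=a(z)}$, which
is a matrix of distortion at most $K$. For $z,z_1$ in the annulus
$B_r\setminus B_{r/4}$, quasisymmetry gives $|S(z_1)c|\asymp|S(z)c|$ for
all $c$. Also $S(z_1)S(z)^{-1}$ has positive determinant, by
connectedness. Hence $S(z_1)a$ is $C$-quasiregular on this annulus.

Let $\xi$ be a real linear function of $a$, with supremum $\xi_+$ and
infimum $\xi_-$ on $B_r\setminus\{z_0\}$. Apply Harnack's inequality on
$\partial B_{r/2}$ to $\xi_+-\xi$ and $\xi-\xi_-$, add the results, and
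use the convex hull property. We find that the oscillation of $\xi$ on
$B_{r/2}\setminus\{z_0\}$ is at most $(1-\beta)(\xi_+-\xi_-)$. On
$\partial B_R$ we have $\|a(z)\|\asymp|h(z)|\le C$. Therefore $a$ has a
limit $a_0$ at $z_0$, with $\|a_0\|\le C$ and
$\|a(z)-a_0\|\le C(|z-z_0|/R)^\beta$. Since
$h-\phi_{a_0}=S(z)(a(z)-a_0)$, this gives
\[
\sup_{B_{2\rho}}|h-\phi_{a_0}|\le C(\rho/R)^\beta
\max_{\|c\|=1}\diam\phi_c(B_{2\rho}).
\]
Caccioppoli's inequality and (Q2) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F$ be given by Proposition~\ref{dipole}, and write
\[
\sigma=\sigma_1,\quad\tilde\sigma=F^*\sigma_2,\quad
\phi_c=u_c+iv_c,\quad\tilde\phi_c=(T\phi_c)\circ F=\tilde u_c+i\tilde v_c .
\]
Then $\tilde\sigma\in\cM_{2K^3}(\Omega)$, the functions $\tilde\phi_c$ are
$\tilde\sigma$-analytic, and $|\phi_c-\tilde\phi_c|\le\delta|c|$ with
$\delta=C|\log\eps|^{-\beta}$. By Lemma~\ref{powers} and the H\"older
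continuity of $F^{-1}$, both families satisfy the hypothesis of
Lemma~\ref{excess}, and their gradients have $L^2$ norm at most $C|c|$ on
$\Omega$ and at least $C^{-1}r^C|c|$ on discs of radius $r$ in $\Omega$.

For $\vartheta\in W^{1,\infty}$ with compact support in $\Omega$ we first
show that
\begin{equation}\label{divcurl}
\Big|\int\vartheta\,(\sigma-\tilde\sigma)\nabla u_c\cdot\nabla\tilde u_e
\dd x\Big|\le C\delta|c||e|\,\|\nabla\vartheta\|_{L^2}.
\end{equation}
Indeed, $(\sigma-\tilde\sigma)\nabla u_c\cdot\nabla\tilde u_e\dd x
=\mathrm d\tilde u_e\wedge\mathrm dv_c-\mathrm du_c\wedge\mathrm d\tilde v_e$,
and $\mathrm du_e\wedge\mathrm dv_c=\mathrm du_c\wedge\mathrm dv_e$
because $\sigma$ is symmetric. So this form equals
\[
\mathrm d(\tilde u_e-u_e)\wedge\mathrm dv_c
-\mathrm du_c\wedge\mathrm d(\tilde v_e-v_e),
\]
and \eqref{divcurl} follows by an integration by parts.

Now let $\|\eta\|_{W^{1,\infty}}=\|g\|_{L^q}=\|\tilde g\|_{L^q}=1$, and
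let the constants depend on $q$ too. Let $R$ be small and $\rho=R^2$.
Denote by $z_j$ the points of $\rho\Z^2\cap\Omega$ at distance at least
$20R$ from $\partial\Omega$. Choose functions $\eta_j\ge0$ supported in
$B_j=B(z_j,\rho)$, with $|\nabla\eta_j|\le C/\rho$, whose sum is at most
$1$ and equals $1$ at distance at least $21R$ from $\partial\Omega$.

Divide the $z_j$ into groups according to a grid of side $R$. For each
group let $B^*$ be the disc of radius $4R$ about one of its points. These
discs have bounded overlap. Let $h$ be $\sigma$-analytic in $B^*$ with
$\re h=u$ on $\partial B^*$. Then
\[
\|\nabla h\|_{L^2(B^*)}\le C\|\nabla u\|_{L^2(B^*)},\qquad
\|\nabla(u-\re h)\|_{L^2(B^*)}\le CR^{2-2/q}\|g\|_{L^q(B^*)} .
\]
Apply Lemma~\ref{excess} to $h$ at each $z_j$ of the group, and call the
resulting coefficient $c_j$. The norms $\|c\|$ which occur are all
comparable to the Euclidean norm $\|\nabla\phi_c\|_{L^2(B^*)}$. If
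$e_1,e_2$ is an orthonormal basis for the latter, the square of the
maximum in the lemma is at most
$C\sum_k\|\nabla\phi_{e_k}\|^2_{L^2(B_j)}$. The sum of these numbers over
the group is at most $C$. Summing over all groups, and using $q\le2$, we
obtain
\begin{equation}\label{replace}
\sum_j\|\nabla(u-u_{c_j})\|^2_{L^2(B_j)}\le CR^\beta,\qquad
|c_j|\le CR^{-C}.
\end{equation}
In the same way $\tilde u$ is approximated by functions
$\tilde u_{\tilde c_j}$.

By Meyers' estimate \cite{Me63}, which extends up to the boundary by
reflection, $\nabla u$ is bounded in $L^{2+\beta}(\Omega)$. So the layer
of width $21R$ along $\partial\Omega$ contributes at most $CR^\beta$ to
the integral in \eqref{estloc}. By \eqref{replace} and the Cauchy--Schwarz
inequality, the integral therefore differs by at most $CR^\beta$ from
\[
\sum_j\int\eta\eta_j\,(\sigma-\tilde\sigma)\nabla u_{c_j}\cdot
\nabla\tilde u_{\tilde c_j}\dd x .
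\]
This sum has at most $CR^{-4}$ terms, so by \eqref{divcurl} it is at most
$C\delta R^{-C}$. Taking for $R$ a small power of $\delta$ proves
\eqref{estloc}. For $\eta=1$ the integral equals
$\int g\,(G_{\tilde\sigma}-G_\sigma)\tilde g\dd x$, and \eqref{est}
follows.
\end{proof}

\section{Stability estimate for the isotropic conductivity}\label{iso}

It remains to prove Corollary~\ref{cor}. Exponents may now depend on $s$,
and constants on $s,N,\Omega,\Gamma$. We work in the model domain. Extend
$F$ to a quasiconformal map of $\C$, by reflection and by the identity. By
(Q2) the Jacobians of $F$ and $F^{-1}$ are bounded in $L^q(\Omega)$ for
some $q=q(K)\in(1,2]$. Let $\delta=C|\log\eps|^{-\alpha}$ be the constant
in \eqref{estloc} for this $q$.

For small $\rho$, mollify and truncate $\gamma_j$ in the original domain.
The Jacobian of the conformal map onto the model is in $L^{3/2}$. So by
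\eqref{apr} and H\"older's inequality we obtain functions $\gamma_j^\rho$
on the model, with values in $[K^{-1},K]$, such that
\begin{equation}\label{moll}
|\nabla\gamma_j^\rho|\le C/\rho,\qquad
\|\gamma_j-\gamma_j^\rho\|_{L^2}+\|(\gamma_2-\gamma_2^\rho)\circ F\|_{L^2}
\le C\rho^{\beta_0}
\end{equation}
for some $\beta_0\in(0,1]$. We call a quantity \emph{small} if it is
$O(\rho^\beta)$.

Let $\vartheta\in C_0^\infty(\Omega)$ be a standard cutoff which equals
$1$ at distance at least $\rho^{\beta_0/2}$ from $\partial\Omega$. Put
$w_k=x_k\vartheta$ and $g_{jk}=-\Div(\gamma_j^\rho\nabla w_k)$ for
$j,k=1,2$. Then $|g_{jk}|\le C\rho^{-2}$, and
$\|\nabla(G_{\gamma_j}g_{jk}-w_k)\|_{L^2}$ is small. We use \eqref{estloc}
with
\[
u=G_{\gamma_1}g_{1k},\qquad\tilde u=(G_{\gamma_2}g_{2l})\circ F,\qquad
\tilde g=(g_{2l}\circ F)\det DF .
\]
Outside a boundary layer of small width we have
$\vartheta=\vartheta\circ F=1$. There $\nabla u$ and $\nabla\tilde u$
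agree with the gradients of $x_k$ and of the $l$-th component of $F$, up
to errors which are small in $L^2$. Hence the matrix
\[
\cA=(\gamma_1I-F^*\gamma_2)DF^T=\gamma_1DF^T-(\gamma_2\circ F)\adj DF
\]
satisfies, for $\eta$ supported outside this layer,
\begin{equation}\label{weak}
\Big|\int\eta\,\cA\dd x\Big|\le C\rho^\beta\|\eta\|_{L^\infty}
+C\delta\rho^{-4}\|\eta\|_{W^{1,\infty}} .
\end{equation}

Let $r=\rho^{n_0}$, with $n_0=n_0(K)$ so large that $\gamma_1^\rho$ and
$\gamma_2^\rho\circ F$ oscillate by at most $C\rho$ on discs of radius
$r$. Choose $\rho=\delta^{1/(n_0+5)}$, and put $F^r=F*\Theta_r$. By
\eqref{weak} and duality, $\cA*\Theta_r$ is small in $L^1$ outside a
slightly wider layer. By \eqref{moll}, and since $DF$ is bounded in $L^2$,
it follows that
\[
\gamma_1^\rho\,(DF^r)^T-(\gamma_2^\rho\circ F)\adj DF^r
\]
is small in $L^1(\Omega)$. If $Y_+$ and $Y_-$ are the conformal and
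anticonformal parts of a $2\times2$ matrix $Y$, then
$\adj Y=Y_+^T-Y_-^T$. Therefore
\[
(\gamma_1^\rho-\gamma_2^\rho\circ F)\,\partial F^r\qquad\text{and}\qquad
(\gamma_1^\rho+\gamma_2^\rho\circ F)\,\bar\partial F^r
\]
are both small in $L^1(\Omega)$.

By symmetry, and because $F$ is the identity off $X$, the function
$\bar\partial F^r$ is small in $L^1(\C)$. It is bounded in $L^{2+\beta}$,
so it is small in $L^2(\C)$. Since $F^r-z$ has compact support,
$\|\partial F^r-1\|_{L^2}=\|\bar\partial F^r\|_{L^2}$. This has two
consequences. First, $\gamma_1-\gamma_2\circ F$ is small in $L^1$, and
being bounded it is small in $L^2$. Second, by Poincar\'e's inequality,
$\|F-z\|_{L^2}\le C\rho^{\beta_2}$ for some $\beta_2>0$. Using
\eqref{moll} with $\rho'=\rho^{\beta_2/2}$ in place of $\rho$, we get
\[
\|\gamma_2\circ F-\gamma_2\|_{L^2}\le C(\rho')^{\beta_0}
+C\|F-z\|_{L^2}/\rho',
\]
which is small. Hence $\|\gamma_1-\gamma_2\|_{L^2}\le C\delta^\beta$ in
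the model, and so also in the original domain. This is \eqref{estiso}.
\qed

\end{document}
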